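\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Res}{\operatorname{Res}}
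\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}
\title{Distinction inside Arthur packets of $\Sp(2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields and let $\pi$ be any square-integrable automorphic representation of $\Sp_{2n}(\A_E)$. We prove that its $\Sp_{2n}(\A_F)$-period is a finite sum of Euler products, indexed by the descents to $F$ of the Arthur parameter of $\pi$. In these descents the Arthur $\SL_2$ is twisted by the quadratic character of $E/F$. We assume neither genericity nor cuspidality, and we impose no local condition. In particular the period vanishes unless the parameter is Galois invariant and each of its Galois invariant cuspidal constituents is distinguished. We also prove that the residues of Eisenstein series which lengthen a block of the parameter preserve and reflect distinction. As an application we characterize the distinguished packets in an infinite family of non-tempered parameters.
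\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $E/F$ be a quadratic extension of number fields, with Galois involution $\theta$ and quadratic character $\omega$. This paper is about periods of automorphic forms on $H(\A_E)$ over $H(\A_F)$, and especially about the non-generic part of the spectrum. Its starting point is the work of Anandavardhanan and Matringe \cite{AM}. They determine which members of a distinguished square-integrable packet of $\SL_n(\A_E)$ have a non-zero period, residual packets included. They also suggest that the predictions of Prasad \cite{Pra} should have a counterpart for non-generic packets.

Two things are expected of a Galois period. It should vanish unless the parameter descends to $F$, and it should then be a sum of Euler products, one for each descent (see \cite{Pra,SV}, and \cite[\S 14.3]{BSV} for non-tempered parameters). The evidence comes from groups of type $A$. For $\GL_n(F)\subset\GL_n(E)$ it is due to Flicker \cite{Fli1} for cusp forms and to Yamana \cite{Yam} for the residual spectrum, the local analogue being \cite{Mat}. Unitary periods of cusp forms were factorized by Jacquet \cite{Jac} and by Feigon, Lapid and Offen \cite{FLO}. For $\SL_2=\Sp_2$ see \cite{AP}. These results rest on Whittaker expansions or on a relative trace formula. Beyond type $A$ there are local results. Beuzart-Plessis and Wan \cite{BW} give a necessary condition for Galois distinction of discrete L-packets of classical groups. Boisseau \cite{Boi} characterizes the distinguished unramified representations of Arthur type for unramified symmetric varieties of split groups.

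We prove both expectations for the whole discrete spectrum of $\Sp_{2n}$. By Arthur \cite[Theorems 1.4.2, 1.5.2, 1.5.3]{Art}, an irreducible space $\pi$ of square-integrable automorphic forms on $\Sp_{2n}(\A_E)$ has a \emph{parameter}
\[\psi=\tau_1[b_1]\boxplus\dots\boxplus\tau_r[b_r].\]
The \emph{blocks} $\tau_i[b_i]$ are distinct. Each $\tau_i$ is a self-dual cuspidal representation of a general linear group over $E$, orthogonal if $b_i$ is odd and symplectic if $b_i$ is even. We put $x_i=(b_i-1)/2$. At almost every place, the Satake parameter of $\pi$ is that of the isobaric sum of the $\tau_i|\det|_E^{j-x_i}$ with $0\le j<b_i$.

\begin{definition}\label{def descent}
Suppose that $\theta$ permutes the blocks of $\psi$. A \emph{descent} of $\psi$ is an isobaric representation of $\GL_{2n+1}(\A_F)$, with trivial central character, of the form
\[\widetilde\psi=\mathop{\boxplus}_{o}\ \mathop{\boxplus}_{j=0}^{b_o-1}\ \widetilde\tau_o\otimes\omega^j|\cdot|^{j-x_o},\qquad \widetilde\tau_o^{\vee}\simeq\widetilde\tau_o\otimes\omega^{b_o-1}.\]
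Here $o$ runs over the $\theta$-orbits of blocks, and $\widetilde\tau_o$ is a cuspidal representation over $F$ whose base change is the sum of the one or two representations $\tau_i$ in $o$. If $\theta$ does not permute the blocks, then $\psi$ has no descent.
\end{definition}

In terms of the conjectural Langlands groups, a descent is an extension of $\psi:L_E\times\SL_2(\C)\to\SO_{2n+1}(\C)$ to
\[\{(w,g)\in L_F\times\GL_2(\C):\det g=\omega(w)\},\]
and not to $L_F\times \SL_2(\C)$.

Write $\cP(\varphi)$ for the integral of $\varphi\in\pi$ over $\Sp_{2n}(F)\backslash\Sp_{2n}(\A_F)$. It converges absolutely, and $\pi$ is \emph{distinguished} if $\cP$ is non-zero on it. At an unramified inert place $v$, the Satake parameter of $\widetilde\psi$ defines an explicit function $\Omega_{\widetilde\psi,v}$ on $\Sp_{2n}(F_v)\backslash \Sp_{2n}(E_v)$ (cf. Proposition \ref{satake}). At an unramified split place, $\Omega_{\widetilde\psi,v}$ is the zonal spherical function.

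\begin{theorem}\label{theorem1}
Let $\pi$ be an irreducible square-integrable automorphic representation of $\Sp_{2n}(\A_E)$ with parameter $\psi$, and let $S$ be a large enough finite set of places of $F$. There are $\Sp_{2n}(F_S)$-invariant linear forms $\cP_{\widetilde\psi}$ on $\pi^{K^S}$, indexed by the descents of $\psi$, such that
\[\cP(\pi(g)\varphi)=\sum_{\widetilde\psi}\cP_{\widetilde\psi}(\varphi)\prod_{v\notin S}\Omega_{\widetilde\psi,v}(g_v)\]
for all $\varphi\in\pi^{K^S}$ and $g\in\Sp_{2n}(\A_E^S)$.
\end{theorem}

\begin{corollary}\label{corollary1}
If $\pi$ is distinguished, then $\theta$ permutes the blocks of $\psi$, and each $\theta$-invariant $\tau_i$ is distinguished by the general linear group over $F$. If $k$ blocks are $\theta$-invariant, the sum in Theorem \ref{theorem1} has $2^{k-1}$ terms. In particular, if $k=1$, the period is a single Euler product outside $S$.
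\end{corollary}

Our second result is an analogue of Yamana's theorem on highest derivatives, whose $\SL_n$ version is in \cite{AM}. Let $\psi^+$ be a parameter obtained from a $\theta$-invariant $\psi$ by replacing $\tau[b]$ and $\tau^\theta[b]$ with $\tau[b+2]$ and $\tau^\theta[b+2]$. We allow $\tau=\tau^\theta$. We also allow $b=0$, in which case blocks are added. Let $\Pi$ be the space of residues at $s=(b+1)/2$ of the Eisenstein series induced from $\tau|\det|_E^s\otimes\pi$. If $\tau\neq\tau^\theta$, we take residues twice, first for $\tau^\theta$ and then for $\tau$.

\begin{theorem}\label{theorem2}
If $\Pi$ is non-zero, it is irreducible and square-integrable with parameter $\psi^+$. It is distinguished if and only if $\pi$ is distinguished and $\psi^+$ has a descent. For $b\geq1$ the second condition follows from the first.
\end{theorem}

This gives the converse of Corollary \ref{corollary1} for an infinite family of packets (cf. Theorem \ref{converse}).

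\begin{corollary}\label{corollary2}
Let $\psi=\mathbf 1[b_0]\boxplus\tau_1[b_1]\boxplus\dots\boxplus\tau_r[b_r]$, where the $\tau_i$ are distinct and symplectic, and $L(1/2,\tau_i)\neq0$ for all $i$. Then $\psi$ is the parameter of a distinguished representation if and only if it has a descent.
\end{corollary}

The proof of Theorem \ref{theorem1} compares no trace formulas, and it has three steps. First, at inert places, the spherical Hecke algebra of $\Sp_{2n}(F_v)$ acts on invariant linear forms. The period therefore defines a zero-dimensional scheme, whose points are families of square roots of the Satake parameters of $\pi$. We must show that this scheme is reduced and that its points are descents.

Second, we compare the schemes of $\pi$ and $\Pi$. To do so we induce once more, from $\tau|\det|_E^s\otimes\Pi$. For $b\ge1$ this Eisenstein series is \emph{holomorphic} at $(b+1)/2$. Its truncated period has two singular terms there, one built from the period of $\pi$ and one from the period of $\Pi$, and they must cancel. When $\tau=\tau^\theta$, the second term involves the unitary periods of $\tau$, and \cite{FLO} then brings in the two descents of $\tau$.

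Third, we lengthen all the blocks until they are far apart. A local constraint on the square roots then leaves no freedom.

We use the regularized periods of \cite{JLR,LR,Zyd}. Poles of intertwining periods are used to detect distinction in \cite{MOY}. Lengthening blocks, and making them far apart, are ideas of M\oe glin, who proved irreducibility results for such residues in the cohomological case \cite{Moe}. Section \ref{local} follows the methods of Hironaka \cite{Hir} and Sakellaridis \cite{Sak}, and the comparison of exponents in Proposition \ref{constraint} is close to that of \cite{Boi}.

\begin{remark}
We do not prove the converse of Corollary \ref{corollary1} in general, and we do not compute the forms $\cP_{\widetilde\psi}$. Our results depend on the theorems of \cite{Art} recalled above, and hence on the inputs of that work. Arthur's multiplicity formula is not used.
\end{remark}

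\section{Notations}

Let $H_n=\Sp_{2n}$ be the group of the form $\langle\,,\rangle$ on $F^{2n}$, with symplectic basis $e_{\pm1},\dots,e_{\pm n}$. Put $G_n=\Res_{E/F}H_n$, $X_n=H_n\backslash G_n$ and $\A=\A_F$. We write $K$ and $K_H$ for the standard maximal compact subgroups. The stabilizer in $G_n$ of the span of $e_1,\dots,e_k$ is $P_k$. We put $\nu=|\det|_E$, and $\times$ and $\rtimes$ denote normalized induction. For a standard parabolic subgroup $P$, the character $\delta_P^{1/2}$ restricts to the modulus character of $P\cap H_n$. Automorphic forms and sections are smooth, and not necessarily $K$-finite.

Fix $\beta\in E^\times$ with $\beta^\theta=-\beta$. A point $\xi=H_ng$ defines the $F$-structure $g^{-1}F^{2n}$ on $E^{2n}$, and the Hermitian form
\[h_\xi(y,y')=\beta\langle gy,(gy')^\theta\rangle.\]
Let $d_i(\xi)$ be its Gram determinant on $e_1,\dots,e_i$.

Let $X^\circ\subset X_{m+n}$ be the open set $d_m\ne0$. For $\xi\in X^\circ$, let $\gamma(\xi)$ be the Gram matrix of $h_\xi$ on $Y=\langle e_1,\dots,e_m\rangle$. It lies in the space $\Herm_m$ of invertible Hermitian matrices. The orthogonal complement of the sum of $Y$ and its conjugate is rational, and it identifies with $Y^\perp/Y$. This defines a point $\xi'\in X_n$. The map $\xi\mapsto(\gamma(\xi),\xi')$ is a torsor under the unipotent radical of $P_m$.

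We shall often use the following fact.
\begin{itemize}
\item[$(*)$] A compactly supported smooth section over a locally closed submanifold of a flag variety extends to a smooth section over the flag variety.
\end{itemize}
For instance, applied to the big cell, it shows that an unnormalized local intertwining operator never vanishes at a value of its parameter.

\section{Non-archimedean theory}\label{local}

Here $E/F$ is an unramified quadratic extension of $p$-adic fields with $p$ odd, and $\beta$ is a unit. We write $v$ for the valuation, $\varpi$ for a uniformizer of $F$, and $q$ for the order of the residue field of $F$. We put
\[\kappa=-q^{-1},\]
which is the value of $\omega|\cdot|$ at $\varpi$.

\subsection{Relative spherical functions}

The set $X_n/K$ is the set of $H_n$-orbits of self-dual $\cO_E$-lattices $\Lambda$. Let $\lambda_1\ge0$ be minimal with $\varpi^{\lambda_1}\Lambda^\theta\subset\Lambda$. As $E/F$ is unramified, some $y\in\Lambda$ has $\beta\langle y,y^\theta\rangle=\varpi^{-\lambda_1}$. Then $y$ and $\varpi^{\lambda_1}y^\theta$ span a self-dual summand of $\Lambda$ in a $\theta$-stable plane. By induction, the $K$-orbits are represented by points $\xi_\lambda$ with $\lambda_1\ge\dots\ge\lambda_n\ge0$. The form of $\xi_\lambda$ is diagonal, and its value at $e_{\pm i}$ has valuation $\mp\lambda_i$.

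Let $W$ be the Weyl group, $\cR_n=\C[z_1^{\pm1},\dots,z_n^{\pm1}]^W$ and $\rho=(n,\dots,1)$. Below, $\alpha>0$ runs over the positive roots of $\SO_{2n+1}$. Put $\val(\xi)=(v(d_i(\xi)/d_{i-1}(\xi)))_i$ and
\[F_z(\xi)=\kappa^{-\langle\rho,\val(\xi)\rangle}z^{\val(\xi)},\qquad \mathbf c(z)=\prod_{\alpha>0}\frac{1+\kappa z^\alpha}{1+z^\alpha}.\]
We also use the $\cR_n$-linear map from Laurent polynomials to $\cR_n$ given by
\[\cD f=\sum_{w\in W}w\Big(f\prod_{\alpha>0}\frac{1-\kappa z^{-\alpha}}{1-z^{-\alpha}}\Big).\]
By Macdonald's identity, $\cD1$ is the Poincar\'e polynomial of $W$ at $\kappa$, which is non-zero. The same holds for Levi subgroups.

\begin{proposition}\label{satake}
For a suitable constant $C\ne 0$, the function
\[\Omega_z(\xi)=C\,\mathbf c(z)^{-1}\int_KF_z(\xi k)\,dk\]
lies in $\cR_n$ for each $\xi$, and $\Omega_z(\xi_0)=1$. It is a Hecke eigenfunction with Satake parameter $z^2$. The map $\Phi\mapsto\widehat\Phi(z)=\int_{X_n}\Phi\,\Omega_z$ is a bijection from $C_c^\infty(X_n)^K$ onto $\cR_n$. For strictly dominant $\lambda$ and a constant $C'\neq0$,
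\begin{equation}\label{HL}
\Omega_z(\xi_\lambda)=C'\kappa^{\langle\rho,\lambda\rangle}\cD(z^\lambda).
\end{equation}
\end{proposition}

We normalize the measure so that $\xi_0K$ has volume one.

\begin{proof}
The integral converges when $|z^\alpha|\le q^{-1}$ for all simple $\alpha$. It is an eigenfunction because $F_z$ transforms by a character under the Borel subgroup.

For a binary Hermitian form $h$ with elementary divisors $\varpi^a,\varpi^b$, where $a\le b$, we have
\begin{equation}\label{rankone}
\int_{\GL_2(\cO_E)}(\zeta/\kappa)^{v(h(ke_1,ke_1))}dk=\frac{\kappa^{-a}}{1+\kappa^2}\cdot\frac{1+\kappa\zeta}{1+\zeta}\cdot\frac{\zeta^a(1-\kappa\zeta)-\zeta^b(\zeta-\kappa)}{1-\zeta}.
\end{equation}
Indeed, take $a=0$ and let $J_b$ be $1+\kappa^2$ times the integral. One finds $J_0$ and $J_1$ by counting isotropic lines over the residue field, and $J_b=1+\zeta^2(J_{b-2}-\kappa^2)$.

Let $Q_+$ be the monoid spanned by the positive roots. Then $\val(\xi_\lambda k)\in-\lambda+Q_+$, with value $-\lambda$ for $k$ near $1$. So $\Omega_z(\xi_\lambda)$ is a formal series supported in $-\lambda+Q_+$, with a non-zero coefficient at $-\lambda$.

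Let $\alpha$ be simple. Average $F_z$ first over the maximal compact subgroup of the corresponding $\GL_2(E)$ or $\SL_2(E)$. Apply \eqref{rankone} with $\zeta=z^\alpha$, noting that $a+b=0$ in the second case. The result is the $\alpha$-factor of $\mathbf c$ times an $s_\alpha$-invariant Laurent polynomial. The other factors of $\mathbf c$ are permuted by $s_\alpha$. Hence the coefficients of our series are $W$-invariant, and its support is finite. Thus $\Omega_z(\xi_\lambda)$ is a non-zero multiple of the orbit sum of $z^\lambda$, plus lower terms. This proves everything but \eqref{HL}.

For generic $z$, consider the linear form $f\mapsto C\mathbf c(z)^{-1}\int_KF_z(\xi k)f(k^{-1})dk$ on the principal series with parameter $z^2$. Its value on the translate by $g$ of the spherical vector is $\Omega_z(\xi g)$. So it is rational in $z$, and it is compatible with the intertwining operators $N_w$ normalized to preserve spherical vectors. Let $\phi$ be the Iwahori-fixed vector supported on the big cell. By \cite[\S 3]{Cas}, the spherical vector is
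\[\sum_w w\Big(\prod_{\alpha>0}\frac{1-\kappa^2z^{2\alpha}}{1-z^{2\alpha}}\Big)N_w^{-1}\phi.\]
For strictly dominant $\lambda$, we have $\val(\xi_\lambda k)=-\lambda$ for every lower unipotent $k\in K$. Taking $\xi=\xi_\lambda w_0^{-1}$, the value of our linear form on $\phi$ is therefore a constant times $\mathbf c(z)^{-1}\kappa^{\langle\rho,\lambda\rangle}z^{-\lambda}$. Since $-1\in W$, this gives \eqref{HL}.
\end{proof}

A $K$-invariant function $p$ on $X_n$ now corresponds to the linear form $\mu_p(\widehat\Phi)=\int\Phi\,p$ on $\cR_n$. We have $p(\xi)=\mu_p(z\mapsto\Omega_z(\xi))$. If $p$ is a Hecke eigenfunction, then $\mu_p$ kills an ideal of finite codimension. It is supported on the square roots of the Satake parameter.

\subsection{Parabolic induction}

For $y\in(\C^\times)^m$, let $\Omega^U_y$ be Hironaka's spherical function on $\Herm_m$ \cite{Hir}. It is the average over $\GL_m(\cO_E)$ of
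\[\prod_i\big((-1)^iq^{(m+1)/2-i}y_i\big)^{v(d_i/d_{i-1})},\]
normalized by $\Omega^U_y(1)=1$. As above, it is a symmetric Laurent polynomial in $y$. Put $\rho_m=n+(m+1)/2$ and $\epsilon=(-1)^{m+n+1}$.

\begin{lemma}\label{local open}
Let $p$ be a Hecke eigenfunction on $X_n/K$, and let $\Re s$ be large. There is a $W$-invariant function $C(z)$, holomorphic near the support of $\mu_p$, such that for all $\Phi\in C_c^\infty(X_{m+n})^K$,
\[\int_{X^\circ}\Phi(\xi)\,|d_m(\xi)|^{s-\rho_m}\,\Omega^U_y(\gamma(\xi))\,p(\xi')\,d\xi=\mu_p\big(C(z)\,\widehat\Phi(\epsilon q^{-s}y,z)\big).\]
\end{lemma}

\begin{proof}
The function $F_{(\epsilon q^{-s}y,z)}(\xi)$ is the product of $|d_m(\xi)|^{s-\rho_m}$, the integrand defining $\Omega^U_y(\gamma(\xi))$, and $F_z(\xi')$. Averaging over the Levi subgroup of $K$ gives the formula for $p=\Omega_z$ in the cone of convergence. Up to a constant, $C$ is the product of the factors of $\mathbf c$ for the roots outside the Levi subgroup.

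Spherical functions have moderate growth, and $\gamma(\xi)^{-1}$ and $\xi'$ are regular on $X^\circ$. So the left side converges for large $\Re s$, locally uniformly in $(y,z)$. The formula extends by analytic continuation, and we differentiate it in $z$ to reach a general $p$.
\end{proof}

Let $P=MU$ be a standard parabolic subgroup, and let $p$ be a function on $M$ which is left invariant under $M\cap H$ and right invariant under $M\cap K$. Put $\widetilde p(umk)=\delta_P^{1/2}(m)p(m)$ and
\[\Ind(p)(g)=\int_{K_H}\widetilde p(kg)\,dk.\]
This is a left $H$-invariant function, and $\Ind$ is transitive. The same definition applies to general linear groups.

For $a\in\C^\times$ there is a unique Hecke eigenfunction on $\GL_2(F)\backslash\GL_2(E)/\GL_2(\cO_E)$ with parameter $(a,a^{-1})$ and value $1$ at the identity. It is a function of the distance to the tree of $F$ inside the tree of $E$. For $a\in(\C^\times)^m$, let $\Omega^{\GL}_a$ be the function on $\GL_{2m}(E)$ induced from the product of these on $\GL_2(E)^m$. It is a Laurent polynomial in $a$. If the principal series with parameter $(a,a^{-1})$ is irreducible, multiplicity one \cite{Fli2} shows that any $\GL_{2m}(F)$-invariant form $\lambda$ on it satisfies
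\begin{equation}\label{GLunique}
\lambda(g\varphi_0)=\Omega^{\GL}_a(g)\lambda(\varphi_0),
\end{equation}
where $\varphi_0$ is the spherical vector.

\begin{lemma}\label{local closed}
On $X_{2m+n}$ we have $\Ind(\Omega^{\GL}_{y^2}\otimes\Omega_z)=\Omega_{(y,-y,z)}$.
\end{lemma}

\begin{proof}
By transitivity we may take $m=1$. We may also take $y$ small and $z$ generic. Let $\chi$ be the unramified character with $\chi(\varpi)=y^2$, and let $I$ be the principal series with parameter $z^2$.

By Lemma \ref{local open}, $\Omega_{(y,-y,z)}$ is proportional to the $K$-average of $|d_2|^{-\rho_2}\Omega^U_{(y,-y)}(\gamma(\xi))\Omega_z(\xi')$. By \eqref{rankone}, $\Omega^U_{(y,-y)}$ comes from the residue at $\zeta=-1$. This is the residue of $|d_1|^s$ at $s=-1$, that is, integration over the isotropic lines. So $\Omega_{(y,-y,z)}$ comes from the invariant form on $\chi\times\chi\rtimes I$ given by integration over one $H$-orbit of isotropic flags $Y_1\subset Y_2$. On this orbit, the Hermitian form is zero on $Y_1$ and non-degenerate on $Y_2$. The integral converges absolutely as $y$ is small.

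Fix $Y_1$. The plane $Y'=Y_1+Y_1^\theta$ is rational and isotropic. The line $Y_2/Y_1$ runs over all lines of $Y_1^\perp/Y_1$ which are not orthogonal to $Y'/Y_1$, and these form a big cell. Moreover $(Y_2+Y_2^\theta)^\perp\to Y'^\perp/Y'$ is a rational isomorphism. Hence integration over $Y_2$ is the standard intertwining operator to $\chi\times\chi^{-1}\rtimes I$, and it does not alter the invariant form on $I$. This operator is a scalar on spherical vectors.

It remains to integrate over the non-rational lines $Y_1\subset Y'$, and then over $Y'$. This gives a multiple of $\Ind(\Omega^{\GL}_{y^2}\otimes\Omega_z)$. Both sides equal $1$ at $\xi_0$.
\end{proof}

\subsection{Spherical representations of Arthur type}

Let $A$ be a finite-dimensional local $\C$-algebra. A homomorphism $\cR_n\to A$ is determined by the image of the polynomial $(t-1)\prod_i(t-z_i)(t-z_i^{-1})$. We identify it with the Cartier divisor $Z$ of this image on $\mathbb G_{m,A}$, and call it an \emph{$A$-point}. Then $Z=Z^{-1}$. The group of divisors is a direct sum over the points of $\C^\times$, so a divisor can be restricted to any subset of $\C^\times$. For $A=\C$, effective divisors are multisets. We write $\kappa Z$ for the translate of $Z$ by $\kappa$. The map $Z\mapsto Z-\kappa Z$ is injective.

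Define $e(t)$ by $|t|=q^{-e(t)}$. A \emph{segment} is a set $\{t,\kappa t,\dots,\kappa^jt\}$. Its \emph{bottom} is $t$, and its \emph{centre} is the mean of $e$ on it. Over $E$ we use the same terms, with $q^{-2}$ in place of $\kappa$ and $q^2$ in place of $q$. Two segments on the same coset with centres in $(-\frac12,\frac12)$ are nested. So a multiset has at most one decomposition into such segments.

Let $\pi$ be an unramified local component of a square-integrable representation, with Satake parameter given by $\psi$. By the Jacquet--Shalika bound \cite{JS}, this parameter is a sum of segments of lengths $b_i$ with centres in $(-\frac12,\frac12)$. Let $\fa$ be the largest ideal of $\cR_n$ killed by all $\mu_p$, where $p(g)=\lambda(\pi(g)\varphi_0)$ and $\lambda$ is $H_n$-invariant.

\begin{proposition}\label{constraint}
Let $Z$ be an $A$-point which kills $\fa$.
\begin{enumerate}
\item We have $Z-\kappa Z=B(Z)-\kappa B(Z)^{-1}$, where $B(Z)$ is effective and supported in $e<\frac12$. The square of each point of its support is the bottom of a segment of $\pi$.
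\item If $A=\C$, then $Z$ is a sum of segments with centres in $(-\frac12,\frac12)$. Their squares are the segments of $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first recall a property of $\pi$. It is a subquotient of a representation induced from characters of general linear groups with exponents in $(-\frac12,\frac12)$, and from a spherical representation which is the Aubert dual of a tempered one \cite{BM,Mui}. Hence, if $(a_1,\dots,a_n)$ occurs in the minimal Jacquet module of $\pi$, each prefix $(a_1,\dots,a_k)$ has mean exponent less than $\frac12$. An irreducible representation of $\GL_k(E)$ has an exponent which begins with a Zelevinsky segment of largest centre \cite{Zel}. Therefore
\begin{equation}\label{prefix}
\text{each prefix is a sum of segments with centres less than }\tfrac12.
\end{equation}

Next, $\lambda\mapsto\mu_p(\cD z^\lambda)$ is an exponential polynomial on $\Z^n$. By \eqref{HL} it describes $p(\xi_\lambda)$ for large $\lambda$. On each coset of $2\Z^n$, the asymptotics of $p$ are governed by the Jacquet module of $\pi$ \cite{KT}. So $\mu_p\circ\cD$ is supported on those $z$ for which $z^2$ occurs in this Jacquet module. As $\cD$ is $\cR_n$-linear, the same holds for the composite $\cD_Z$ of $\cD$ with $\cR_n\to A$.

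(1) Let $c_Z(t)=\prod_{a\in Z}(t-\kappa a)/(t-a)$. If $t^2=\kappa$, then $c_Z(t)=-t^{2n+1}$ for generic $Z$. Hence the poles in $\C^\times$ of
\[g(t)=\frac{t^2-1}{t^2-\kappa}\big(c_Z(t)+t^{2n+1}\big)\]
are generically the $z_i^{\pm1}$. Let $f$ be a Laurent polynomial in one variable. Summing first over the stabilizer of $z_1$ in $W$, we get
\[\cD_Z(f(z_1))=C\sum_{a\in\C^\times}\Res_{t=a}f(t)g(t)\frac{dt}t,\qquad C\ne0.\]
The sum is minus the sum of the residues at $0$ and $\infty$. So the identity holds over $\cR_n$, and hence over $A$. By \eqref{prefix}, the left side is supported in $e<\frac12$. So $g$, and with it $c_Z$, is regular on $e\ge\frac12$. In other words $\kappa Z-Z$ is effective there. The involution $t\mapsto\kappa/t$ changes the sign of this divisor and sends $e$ to $1-e$. This proves the first assertion. For the second, reduce modulo the maximal ideal of $A$ and take squares.

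(2) By (1), the multiplicity function of $Z$ on a coset $L$ of $\kappa^\Z$ first increases and then decreases. So the sets on which it is at least $j$ are segments, and $Z|_L$ is their sum. If $L=L^{-1}$, they have centre $0$.

Suppose that $L\ne L^{-1}$. Represent $Z$ by $z=(y,z')$, where $y$ lists $Z|_L$. Let $M$ be the corresponding maximal Levi subgroup. For roots $\alpha$ outside $M$ we have $z^\alpha\notin\kappa^\Z$, and $W_M$ is the stabilizer of the set $W_Mz$. Take $f$ equal to $1$ to high order on $W_Mz$, and to $0$ to high order on the rest of $Wz$. Then $\cD_Zf\neq0$, by Macdonald's identity for $M$. So a permutation of $y^2$ is a prefix as in \eqref{prefix}. Squaring is injective on $L$, so $Z|_L$ is a sum of segments with centres less than $\frac12$.

Let the $j$-th level set extend from $e=a$ to $e=b$. Its top lies in at least $j$ of these segments, and each of them has its bottom below $1-b$. Thus $a+b<1$. The same argument for $L^{-1}$ gives $a+b>-1$. The last assertion follows from the uniqueness of such decompositions.
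\end{proof}

\section{An archimedean prerequisite for the global theory}

The partial $L$-functions which occur in Section \ref{chains} have trivial zeros. The next lemma shows that archimedean intertwining operators compensate for them.

For $\tau$ cuspidal and self-dual, let $\Speh[y,z]_\tau$ be the Langlands quotient of $\tau\nu^z\times\tau\nu^{z-1}\times\dots\times\tau\nu^y$. In this section, all representations and $L$-factors are taken at one archimedean place of $E$. Let $\Delta$ be a product of representations $\Speh[x+1,x+c]_\tau$, with the same $x\ge0$ and $c$. Let $\Delta_i=\Speh[-l_i,-x_i-1]_{\tau_i}$ for $1\le i\le k$.

\begin{lemma}\label{arch}
Let $\Pi$ be a non-zero subrepresentation of $\Delta_k\times\dots\times\Delta_1\rtimes\pi$. Suppose that the $l_i$ are large in terms of $\Delta$, the $x_i$ and the $\tau_i$. Then the standard operator
\[M(u):\Delta\nu^u\rtimes\Pi\to\Delta^\vee\nu^{-u}\rtimes\Pi\]
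has a pole at $u=0$ of order at least that of $\prod_iL(u-l_i,\Delta\times\tau_i)$.
\end{lemma}

\begin{proof}
Let $N$ be the order in question, and fix an even integer $u_1\ge\max x_i$. As the $l_i$ are large, the product also has a pole of order $N$ at $u_1$.

Write $M(u)=M''(u)M'(u)$. The operator $M'$ moves $\Delta\nu^u$ past the $\Delta_i$ and dualizes it, and $M''$ moves $\Delta^\vee\nu^{-u}$ back to the left. Up to an exponential factor,
\[M''(u)^{-1}=\prod_i\frac{L(u-x_i,\Delta\times\tau_i)}{L(u-l_i,\Delta\times\tau_i)}\cdot N''(u),\]
where $N''(u)$ is a product of normalized operators $\Delta^\vee\nu^{-u}\times\Delta_i\to\Delta_i\times\Delta^\vee\nu^{-u}$. Normalized operators for local components of the discrete spectrum of general linear groups are holomorphic on the closed positive chamber (\cite[\S I]{MW1}, \cite[Proposition 4.2]{MS}). The point $u_1$ is in this chamber because the $l_i$ are large. The numerators above are finite at $u_1$. So $M''(u)^{-1}$ vanishes to order at least $N$ there.

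On the other hand, $M'(u)f(1)$ is an integral over a locally closed submanifold of the Grassmannian on which the sections of $\Delta\nu^u\rtimes\Pi$ live. By $(*)$, we can choose $f$ such that it is entire and non-zero at $u_1$. Hence $M(u)$ has a pole of order at least $N$ at $u_1$.

Finally, multiply sections by the smooth function $g\mapsto|\det(\langle g^{-1}e_i,e_j\rangle)|^{u_1}$, where $i$ and $j$ run up to the degree of $\Delta$. This changes $u$ into $u-u_1$, and it does not change the integrand defining $M(u)f(1)$. So the pole at $0$ has order at least $N$.
\end{proof}

\section{The global setting}

From now on $E/F$ is a quadratic extension of number fields.

\subsection{Exponents and poles of Eisenstein series}

A \emph{letter} is a twist $\tau\nu^x$ of a self-dual cuspidal representation. The \emph{segment} $[y,z]_\tau$ is the word $\tau\nu^y,\tau\nu^{y+1},\dots,\tau\nu^z$. The \emph{slope} of a word is the mean of its numbers $x$, weighted by the degrees.

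An \emph{exponent} of an automorphic form is a word $a_1,\dots,a_k$ such that $a_1\otimes\dots\otimes a_k\otimes\pi_0$ occurs in the cuspidal part of a constant term, for some cuspidal $\pi_0$. The \emph{support} of a square-integrable representation is $\sum_i[-x_i,x_i]_{\tau_i}$. That of a form with the exponent above is $\sum_j(a_j+a_j^\vee)$ plus the support of $\pi_0$. These definitions are consistent by \cite{JS}. The forms in this subsection have a single support, with all $x\in\frac12\Z$.

A form is square-integrable if and only if all prefixes of its exponents have negative slope \cite[I.4.11]{MW2}. We call it \emph{tempered} if these slopes are at most $0$. Among the prefixes of largest slope, take one of least degree. By the same criterion, the corresponding part of the constant term is square-integrable modulo the centre on the general linear factor. By \cite{MW1}, this prefix is a segment. Splitting it off and using induction gives the following facts.
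\begin{itemize}
\item[(E1)] The largest slope of a prefix is attained by a segment.
\item[(E2)] For a square-integrable form, the letters of any prefix can be partitioned into segments of negative slope.
\item[(E3)] The support of a tempered form is a sum of segments of slope $0$. If the form is not square-integrable, one of these segments is repeated.
\end{itemize}
A decomposition into segments of slope $0$ is unique.

Let $\pi$ be irreducible and square-integrable on $G_n$, with parameter $\psi$. Let $\tau$ be a self-dual cuspidal representation of $\GL_m(\A_E)$. We write $\pi_{\tau,x}$ for the generalized $\tau\nu^{-x}$-component of the constant term of $\pi$ along $P_m$.

\begin{lemma}\label{first letter}
If $\pi_{\tau,x}\ne0$, then $\tau[2x+1]$ is a block of $\psi$.
\end{lemma}

\begin{proof}
We have $x>0$. Let $\phi$ be a form on $G_{n-m}$ occurring in $\pi_{\tau,x}$. Suppose that an exponent of $\phi$ begins with a segment $[-y,z]$ with $z\ge y+1$. A segment of negative slope containing its last letter has at least $2z+2$ letters. Together with $\tau\nu^{-x}$ we have only $y+z+2$ letters, which contradicts (E2). So $\phi$ is tempered by (E1). By (E3), the support of $\pi$ is still a sum of segments of slope $0$ after removal of $\tau\nu^{\pm x}$. This gives the lemma.
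\end{proof}

Let $E(f,s)$ be the Eisenstein series of a holomorphic section $f$ of $\tau\nu^s\rtimes\pi$, and let $M(s)$ be the global intertwining operator. Fix $b\ge0$ and put $s_0=(b+1)/2$. We say that $\tau[b]$ \emph{can be lengthened} in $\psi$ if $\tau[b+2]$ is not a block, and either $\tau[b]$ is a block, or $b=0$ and $\tau$ is symplectic.

\begin{lemma}\label{poles}
\begin{enumerate}
\item If a segment of non-negative slope begins an exponent of a polar coefficient of $E(f,s)$ at $s_0$, then it is $[-s_0,s_0]_\tau$.
\item If $b\ge1$ and $\tau[b]$ is not a block, then $E(f,s)$ is holomorphic at $s_0$.
\item If $\tau[b]$ can be lengthened, then the pole at $s_0$ is at most simple. The residues are square-integrable, and their parameter has $\tau[b+2]$ in place of $\tau[b]$.
\item If $\tau[b+2]$ is not a block, then the polar part of $M(s)f$ is the $\tau\nu^{-s_0}$-component of the constant term of the polar part of $E(f,s)$.
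\end{enumerate}
\end{lemma}

\begin{proof}
The exponents of $E(f,s)$ are those of $\pi$ with one letter $\tau\nu^{\pm s}$ inserted. A segment as in (1) must therefore contain the inserted letter $\tau\nu^{s_0}$, and (E2) applies to its other letters. So it is either $[-s_0,s_0]_\tau$ or the single letter $\tau\nu^{s_0}$. The latter only occurs in the term $f$ of the constant term, which is holomorphic. This proves (1).

The polar coefficients are therefore tempered. Their support is that of $\pi$ plus $\tau\nu^{\pm s_0}$. So (E3) gives (2), and it shows that all polar coefficients are square-integrable in case (3). The Casimir eigenvalue of $E(f,s)$ has non-zero derivative at $s_0$. A multiple pole would thus give a non-semisimple action on square-integrable forms, which is impossible.

For (4), the other terms which could contribute to this component come from $\pi_{\tau,s_0}$. This is zero by Lemma \ref{first letter}.
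\end{proof}

In case (3) we write $\cE(\tau,\pi)$ for the space of residues. The value of $s_0$ will be clear from the context.

\subsection{Truncated periods}

Let $\cP^T(\phi)$ be the period of the mixed truncation of an automorphic form $\phi$. We use the following properties, which hold for every Galois pair, including the split one (\cite{JLR}, \cite[\S 8]{LR}, \cite{Zyd}).
\begin{itemize}
\item[(T1)] $\cP^T(\phi)$ is holomorphic in holomorphic families. It is an exponential polynomial in $T$, whose exponents are among the central exponents of the constant terms of $\phi$.
\item[(T2)] Suppose that no central exponent along a maximal parabolic subgroup is zero. Then the polynomial part of $\cP^T(\phi)$ is a constant $\cP(\phi)$. It is $H(\A)^1$-invariant, and it is the usual period when the latter converges absolutely.
\item[(T3)] Let $T_k$ be the coordinate of $T$ attached to $P_k$. Up to a non-zero constant, $\partial\cP^T(\phi)/\partial T_k$ is the integral over $K_H$ of the truncated period of the normalized constant term along $P_k$, taken on the slice $\log|\det|_E=T_k$ of the Levi subgroup.
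\end{itemize}
On a Siegel set, a square-integrable form $\varphi$ is bounded by $\delta^{1/2}$ times a decaying exponential \cite[I.4.1]{MW2}. So its period converges absolutely, and the period of the right translate of $|\varphi|$ by $g$ has moderate growth in $g$.

Suppose now that $\pi_{\tau^\theta,s_0}$ is either zero or equal to $\tau^\theta\nu^{-s_0}\otimes\pi^-$, with $\pi^-$ irreducible and square-integrable. In the first case put $\ell(f,s)=0$. In the second case, taking this component maps $f$ to a section $f^-$ of $\tau\nu^s\times\tau^\theta\nu^{-s_0}\rtimes\pi^-$. Let $E^{\GL}(f^-,s)$ be its Eisenstein series along the factor $\GL_{2m}$, and put
\begin{equation}\label{ell}
\ell(f,s)=\int_{K_H}(\cP^{\GL}\otimes\cP)\big(E^{\GL}(f^-,s)(\,\cdot\,k)\big)\,dk.
\end{equation}
Here $\cP^{\GL}$ is the regularized period over $\GL_{2m}(\A)^1$. By \cite{MW1}, $E^{\GL}(f^-,s)$ and $\ell(f,s)$ are holomorphic at $s_0$, unless $s_0=\frac12$ and $\tau=\tau^\theta$. In that case they have at most a simple pole. When $\ell$ is holomorphic, $\ell(\,\cdot\,,s_0)$ is an $H(\A)$-invariant form.

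\begin{proposition}\label{identity}
There is a constant $C\ne0$ for which
\begin{equation}\label{sum}
\cP(E(f,s))+C\,\frac{\ell(f,s)}{s-s_0}
\end{equation}
has the following properties.
\begin{enumerate}
\item If $E(f,s)$ and $\ell(f,s)$ have poles of order at most $j\geq 0$ at $s_0$, then so does \eqref{sum}.
\item If $\ell(f,s)$ is holomorphic at $s_0$, and $E(f,s)$ has at most a simple pole with square-integrable residue, then the residue of \eqref{sum} is $\cP(\Res_{s_0}E(f,s))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For generic $s$, expand $\cP^T(E(f,s))$ according to its exponents in $T$. Let $I_s(T)$ be the sum of the terms whose exponent vanishes at $s=s_0$. It is extracted by a differential operator in $T$ whose coefficients are holomorphic at $s_0$. So its pole has order at most that of $E(f,s)$. In case (2), its residue is $\cP(\Res_{s_0}E(f,s))$.

The exponent which is identically zero contributes $\cP(E(f,s))$. Consider another one, attached to a Levi subgroup with first factor $\GL_k$. As $\pi$ is square-integrable, this factor must contain the letter $\tau\nu^{s}$, and $k>m$. The central exponents on the other factors are constant, hence zero. So the term has the form $p_k(T)e^{zT_k}$, with $z=m(s-s_0)/k$ and $p_k$ a polynomial.

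We compute $(\partial/\partial T_k+z)p_k$ by (T3). The relevant part of the constant term is a sum of products $\nu^z\phi_1\otimes\phi_2$, multiplied by polynomials in $T_k$. Each $\phi_1$ is a form on $\GL_k(\A_E)$ whose cuspidal support consists of $\tau\nu^{s-z}$ and of letters $a_j\nu^{-z}$, with $a_j$ independent of $s$. For generic $s$, (T2) applies to $\phi_1$. So each product contributes a multiple of $\cP^{\GL}(\phi_1)$.

If $\cP^{\GL}(\phi_1)\ne0$, then the support of $\phi_1$ is stable under conjugate duality, by \cite{Fli2} and \cite{JS}. For generic $s$ this requires $\tau^\theta\nu^{z-s}=a_j\nu^{-z}$ for some $j$. Hence $k=2m$ and $a_j=\tau^\theta\nu^{-s_0}$. The corresponding part of the constant term is $E^{\GL}(f^-,s)$. Therefore $p_k=0$ for $k\ne2m$, and
\[I_s(T)=\cP(E(f,s))+C\,\frac{e^{(s-s_0)T_{2m}/2}}{s-s_0}\,\ell(f,s).\]
Both assertions follow.
\end{proof}

\subsection{Lengthening the blocks}\label{chains}

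\begin{proposition}\label{irreducible}
Suppose that $\tau[b]$ can be lengthened, and let $R=\Res_{s_0}M(s)$. The constant term maps $\cE(\tau,\pi)$ isomorphically onto the image of $R$, and this image is zero or irreducible. If it is non-zero, then $\cE(\tau,\pi)_{\tau,s_0}=\tau\nu^{-s_0}\otimes\pi$.
\end{proposition}

\begin{proof}
Surjectivity and the last assertion follow from Lemma \ref{poles}(4).

Let $\phi$ lie in the kernel. We repeat the proof of Proposition \ref{identity} for the split pair, that is, for the truncated inner product of $E(f,s)$ and $\phi$. For generic $s$ the regularized inner product is zero, by invariance. The terms with $k>m$ vanish, because only one of the two supports on $\GL_k$ moves with $s$, and it does not move by a central twist. The term with $k=m$ pairs $f$ with the $\tau\nu^{-s_0}$-component of $\phi$, which is zero. So $\phi$ is orthogonal to $\cE(\tau,\pi)$, and $\phi=0$.

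For irreducibility we adapt an argument of \cite{KKKO}. Let $\Pi\subset\tau\nu^{-s_0}\rtimes\pi$ be an irreducible summand of the image of $R$. The intertwining operator of $\tau\nu^s\rtimes(\tau\nu^{-s_0}\rtimes\pi)$ maps $\tau\nu^s\rtimes\Pi$ to $\tau\nu^{-s}\rtimes\Pi$. It factors as
\[M^{\GL}(s-s_0)\circ(1\times M(s))\circ M^{\GL}(s+s_0),\]
where $M^{\GL}$ is the operator for $\tau\times\tau$. As $\tau\times\tau$ is irreducible, $M^{\GL}(0)$ is a non-zero scalar. Let $M^*$ be the leading term of $M^{\GL}(s+s_0)$ at $s_0$. Its order is that of $L^S(s+s_0,\tau\times\tau)$. We obtain
\[(1\otimes R)\big((M^*f)(1)\big)\in\tau\nu^{-s_0}\otimes\Pi\qquad\text{for all }f\in\tau\nu^{s_0}\rtimes\Pi.\]

Let $Y_0=\langle e_1,\dots,e_m\rangle$. The isotropic $m$-spaces $Y\subset Y_0^\perp$ with $Y\cap Y_0=0$ form an affine bundle over the isotropic Grassmannian of $Y_0^\perp/Y_0$. Locally, $f\mapsto(M^{\GL}f)(1)$ applies the evaluation $\Pi\to\tau\nu^{-s_0}\otimes\pi$, which has dense image, and then integrates along the fibres of this bundle. Apply $(*)$ at the places of an arbitrarily large set $S$. It follows that the vectors $(M^*f)(1)$ span a dense subspace of $\tau\nu^{-s_0}\otimes(\tau\nu^{s_0}\rtimes\pi)$. So the image of $R$ is $\Pi$.
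\end{proof}

Let $\sigma_1,\dots,\sigma_d$ be distinct, and suppose that each $\sigma_j[b]$ can be lengthened $c$ times in succession in $\psi$. Put $x=(b-1)/2$ and
\[\Delta=\Speh[x+1,x+c]_{\sigma_1}\times\dots\times\Speh[x+1,x+c]_{\sigma_d}.\]
Starting from $\pi$, take residues for $\sigma_1,\dots,\sigma_d$ at $x+1$, then at $x+2$, and so on up to $x+c$.

\begin{lemma}\label{chain}
Suppose that the intertwining operator of $\Delta\nu^u\rtimes\pi$ has a pole of order at least $d$ at $u=0$ on $K^S$-fixed vectors. Then these $cd$ residual representations are non-zero and unramified outside $S$. The last one embeds in $\Delta^\vee\rtimes\pi$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_{cd}$ be the letters used, in order, and give each its own complex variable. The composite of the successive operators $R$ is the iterated residue of the operator
\[a_{cd}\times\dots\times a_1\rtimes\pi\longrightarrow a_{cd}^\vee\times\dots\times a_1^\vee\rtimes\pi.\]
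By Proposition \ref{irreducible}, its image is isomorphic to the last residual representation. Factor this operator as $M_2M_1$, where $M_1$ reverses the order of the letters.

Near our point, $M_1$ has $d(c-1)$ simple polar hyperplanes, which link consecutive letters with the same $\sigma_j$. Its multiple residue maps onto $\Delta\rtimes\pi$ \cite{MW1}. The operator $M_2$ is a product of the operators of the $a_j\rtimes\pi$, and of operators for general linear groups which are holomorphic here. By Lemma \ref{poles}, it has at most $d$ simple polar hyperplanes, given by the variables of $a_1,\dots,a_d$.

These $cd$ hyperplanes cross normally. So the iterated residue is the residue of $M_1$, followed by the coefficient of $u^{-d}$ in the operator of $\Delta\nu^u\rtimes\pi$. This is non-zero on $K^S$-fixed vectors, and its image lies in $\Delta^\vee\rtimes\pi$.
\end{proof}

On $K^S$-fixed vectors, the operator of $\Delta\nu^u\rtimes\pi$ is the product of the local operators at $S$ and of the Gindikin--Karpelevich factor
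\begin{equation}\label{GK}
\frac{L^S(2u,\Delta,\wedge^2)}{L^S(2u+1,\Delta,\wedge^2)}\prod_{i}\frac{L^S(u-x_i,\Delta\times\tau_i)}{L^S(u+x_i+1,\Delta\times\tau_i)},
\end{equation}
where $i$ runs over the blocks of $\psi$.

\begin{proposition}\label{far}
Suppose that $\psi$ is $\theta$-invariant, and order its orbits $o_1,\dots,o_k$ by decreasing length. There are integers $c_1\gg\dots\gg c_k\ge1$ with the following property. If we lengthen $o_1$ by $c_1$ steps, then $o_2$ by $c_2$ steps, and so on, all the residual representations obtained are non-zero. They are unramified outside any set $S$ outside which $\pi$ and $\psi$ are unramified and match.
\end{proposition}

\begin{proof}
We choose $c_k$ first, and then each $c_i$ large in terms of the later ones. We apply Lemma \ref{chain} to each orbit in turn, so $d$ is $1$ or $2$.

Consider \eqref{GK} for the current representation at $u=0$. The first factor and the denominators are finite and non-zero. The blocks which have not yet been lengthened give Rankin--Selberg values at points $\ge1$. These are non-zero \cite{Sha}, and they contribute a pole of order exactly $d$.

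A block already lengthened to $\tau'[2l+1]$ gives $L^S(u-l,\Delta\times\tau')$ with $l$ large. The complete $L$-function is finite and non-zero at $u=0$, by the functional equation. Its factors at the finite places of $S$ are also finite there. So the partial $L$-function vanishes to the order of the pole of the archimedean factors.

By the embeddings obtained at the earlier stages, Lemma \ref{arch} applies at each archimedean place. It compensates for all these zeros. The operators at the finite places of $S$ do not vanish, by $(*)$. So the pole has order at least $d$.
\end{proof}

\section{Distinction inside global Arthur packets}

\subsection{The algebra attached to a period}

Let $S$ contain the archimedean places, the dyadic places, and the places which ramify in $E$ or at which $\beta$ is not a unit. We also require that, outside $S$, the representations under consideration are unramified and match their parameters. Let $\Sigma$ be the set of inert places outside $S$. From now on $\cR_n$ denotes the tensor product of the local rings over $v\in\Sigma$.

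By Proposition \ref{satake}, each $r\in\cR_n$ is the transform of a function $\Phi_r$ on $X_n(\A_\Sigma)$. For an $H(\A)$-invariant form $\lambda$ and a $K_\Sigma$-fixed vector $\varphi$, put
\[\lambda_r(\varphi)=\int_{X_n(\A_\Sigma)}\Phi_r(g)\lambda(g\varphi)\,dg.\]
This is the value of $\lambda$ on a finite combination of translates of $\varphi$.

\begin{definition}
Let $\fa(\pi)$ be the largest ideal of $\cR_n$ such that $\cP_r$ vanishes on $\pi^{K_\Sigma}$ for all $r\in\fa(\pi)$. We put $A(\pi)=\cR_n/\fa(\pi)$.
\end{definition}

The algebra $A(\pi)$ is a union of finite-dimensional subalgebras. It is non-zero exactly when $\pi$ is distinguished. Let $A$ be $\C$ or the localization of such an algebra at a maximal ideal. An $A$-point of $A(\pi)$ is a family $Z=(Z_v)_{v\in\Sigma}$ of divisors, and Proposition \ref{constraint} applies to each $Z_v$.

An isobaric representation $D$ of $\GL_m(\A_F)$ which is unramified on $\Sigma$ also defines a family of divisors, by its Satake parameters. We denote it by the same letter, so that $\kappa D=D\otimes\omega|\cdot|$. The formula
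\[r|_D(Z)=r(Z+D+D^{-1})\]
defines a homomorphism $\cR_{m+n}\to\cR_n$. It is surjective, as one sees on power sums.

We now study the two terms of \eqref{sum}. If $\tau=\tau^\theta$, we write $\widetilde\tau^+$ and $\widetilde\tau^-=\widetilde\tau^+\otimes\omega$ for the two representations whose base change is $\tau$ \cite{AC}. They are distinct, and they are permuted or fixed by duality. Put $D^\pm(s)=\widetilde\tau^\pm|\cdot|^{-s}$.

\begin{lemma}\label{global open}
\begin{enumerate}
\item If $\tau\ne\tau^\theta$, or if $\pi$ is not distinguished, then $\cP(E(f,s))=0$.
\item Let $\tau=\tau^\theta$, and let $r\in\cR_{m+n}$ involve only a finite set $\Sigma'$ of places. Let $s$ be generic, with $\Re s$ large in terms of $\Sigma'$. If $r|_{D^\pm(s)}\in\fa(\pi)$ for both signs, then $\cP_r(E(f,s))=0$ for all $K_\Sigma$-fixed $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a finite split place $v_0$. The orbits of $H(F_{v_0})$ on the flag variety are orbits of pairs of isotropic $m$-spaces. Off the open orbit, the pairing between the two spaces has a radical. Consider the action of the scalars on this radical. By the geometric lemma, such an orbit supports an invariant form only for finitely many values of $q_{v_0}^{-s}$. So for generic $s$ it is enough to treat sections supported on the open orbit at $v_0$.

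Such a section is a sum of convolutions of sections $f'$ of the same kind with test functions, which we take with small support at $v_0$. Let $\Phi$ be the image on $X_{m+n}(\A)$ of such a test function. When we unfold the period, only $X^\circ(F)$ contributes. The stabilizers in $P_m$ of its points are the groups $U(\gamma)\times H_n$. We get the integral over $k\in K$ of a sum of terms
\begin{equation}\label{unfolded}
\int_{X^\circ(\A)}\Phi(\xi k)\,|d_m(\xi)|^{s-\rho_m}\,u_\phi(\gamma(\xi))\,p_\varphi(\xi')\,d\xi,
\end{equation}
where $f'(k)=\sum\phi\otimes\varphi$. Here $p_\varphi(g)=\cP(g\varphi)$. For rational $\gamma$, the value $u_\phi(\gamma\cdot g)$ is the $U(\gamma)$-period of $g\phi$, and $u_\phi$ is zero off these orbits.

All of this converges absolutely for large $\Re s$. Indeed $\phi$ is bounded, the periods of $|\varphi|$ have moderate growth, and $\xi'$ is regular on $X^\circ$. So the integrand is dominated by $|\Phi|\,|d_m|^{\Re s-N}$ for some $N$. By (T2), the unfolded expression equals the regularized period.

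Unitary periods of $\tau$ vanish if $\tau\neq\tau^\theta$, as one sees at the split places. This proves (1).

For (2) we take $\Phi_\Sigma=\Phi_r$ and use \cite[Theorem 10.2]{FLO}. It states that $u_\phi$ is a sum of two Euler products, attached to $\widetilde\tau^+$ and $\widetilde\tau^-$. Their factors at $v\in\Sigma$ are multiples of $\Omega^U_{y_v^\pm}$, where $y^\pm_v$ is the Satake parameter of $\widetilde\tau^\pm$ (see \cite{Off} for the local factors on principal series). Integrate \eqref{unfolded} over the places of $\Sigma'$ first, and apply Lemma \ref{local open}. Each of the two terms becomes the value of a linear form which kills $\fa(\pi)$ on a multiple of $r|_{D^+(s)}$ or of $r|_{D^-(s)}$. The sign $\epsilon$ and duality can only exchange these two elements. Hence the integral is zero.
\end{proof}

Let $\mathrm{AI}(\tau)$ be the automorphic induction of $\tau$ to $F$. It is $\widetilde\tau^+\boxplus\widetilde\tau^-$ if $\tau=\tau^\theta$.

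\begin{lemma}\label{global closed}
Suppose that $\pi_{\tau^\theta,s_0}=\tau^\theta\nu^{-s_0}\otimes\pi^-$.
\begin{enumerate}
\item If $\pi^-$ is distinguished, then some $\ell(f,s)$ has the same order at $s_0$ as the Asai $L$-function $L^S(s+s_0,\tau,\As)$.
\item Let $s_0\ge1$ and $D=\mathrm{AI}(\tau)|\cdot|^{-s_0}$. If $\fb$ is an ideal with $\ell_r(\,\cdot\,,s_0)=0$ for all $r\in\fb$, then $\fb|_D\subset\fa(\pi^-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use \cite[Theorems 23 and 36]{JLR}. They express the regularized period of $E^{\GL}$ as the integral over $\GL_m(\A_E)\backslash\GL_{2m}(\A)$ of the natural non-zero pairing between $\tau$ and $\tau^\theta$. Outside a large set $S'$, this integral contributes
\[L^{S'}(s+s_0,\tau,\As)\big/L^{S'}(s+s_0+1,\tau,\As\otimes\omega).\]
At $S'$, combine it with the integral over $K_H$ in \eqref{ell}. We get an integral over the $H(F_{S'})$-orbit of those $m$-spaces $Y$ for which $Y+Y^\theta$ is isotropic of dimension $2m$. At the base point, the integrand applies to the value of $f$ the composite
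\[\tau\otimes\pi\longrightarrow\tau\otimes\tau^\theta\otimes\pi^-\longrightarrow\pi^-\overset{\cP}{\longrightarrow}\C,\]
which is non-zero. By $(*)$, we can make the restriction of $f$ to the orbit a small bump at this point. The integral at $S'$ is then entire, and non-zero at $s_0$.

(2) Formula \eqref{GLunique} applies to $\cP^{\GL}$ at each $v\in\Sigma$ for generic $s$, and so at $s_0$ by continuity. The Satake parameter of $D$ at $v$ is $(y,-y)$, where $y^2$ is that of $\tau\nu^{-s_0}$. By Lemma \ref{local closed}, $\ell_r(f,s_0)$ is therefore given by \eqref{ell} with $\cP_{r|_D}$ in place of $\cP$. If $\cP_{r|_D}$ is non-zero on the $K_\Sigma$-fixed vectors of $\pi^-$, then the argument of (1), with $S'$ disjoint from $\Sigma$, shows that $\ell_r\ne0$. As $\fb|_D$ is an ideal, (2) follows.
\end{proof}

\subsection{Lifting points to residual representations}

Let $\psi$ be $\theta$-invariant, and let $o$ be the orbit of a block $\tau[b]$, with $b\ge1$, which can be lengthened. Put $\Pi=\cE(\tau,\pi)$ if $\tau=\tau^\theta$, and $\Pi=\cE(\tau,\cE(\tau^\theta,\pi))$ otherwise. Suppose that $\Pi$ is non-zero, and that these residual representations are unramified outside $S$. By a \emph{descent of $o$} we mean $\widetilde\tau^\pm$ in the first case and $\mathrm{AI}(\tau)$ in the second.

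\begin{proposition}\label{lifting}
Let $Z$ be an $A$-point of $A(\pi)$. Suppose that $A=\C$, or that every $\C$-point of $A(\Pi)$ comes from a descent of the parameter of $\Pi$. Then there is a descent $\widetilde\tau$ of $o$ such that $Z+D+D^{-1}$ is an $A$-point of $A(\Pi)$, where $D=\widetilde\tau|\cdot|^{-s_0}$.
\end{proposition}

\begin{proof}
Suppose first that $\tau\ne\tau^\theta$. Apply Proposition \ref{identity}(2) to $\tau\nu^s\rtimes\cE(\tau^\theta,\pi)$. By Lemma \ref{global open}(1), it reads
\begin{equation}\label{pair}
\cP(\Res_{s_0}E(f,s))=C\,\ell(f,s_0).
\end{equation}
So $\fa(\Pi)|_D\subset\fa(\pi)$ by Lemma \ref{global closed}(2), which is the assertion.

Now let $\tau=\tau^\theta$, and consider the Eisenstein series of $\tau\nu^s\rtimes\Pi$. Since $\tau[b]$ is not a block of $\Pi$, they are holomorphic at $s_0$ by Lemma \ref{poles}(2). Proposition \ref{identity}(1) gives
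\begin{equation}\label{key}
\lim_{s\to s_0}(s-s_0)\cP(E(f,s))=-C\,\ell(f,s_0),
\end{equation}
where $\ell$ is built from the period of $\pi$.

Put $D^\pm=D^\pm(s_0)$. Let $\fb_\pm(s)$ be the kernel of the surjection $\cR_{2m+n}\to A(\Pi)$ given by $r\mapsto r|_{D^\pm(s)}$, and let $\fb_\pm=\fb_\pm(s_0)$. On a finite set of places these maps have a fixed finite-dimensional image. By Cramer's rule, any $r_\pm\in\fb_\pm$ is the value at $s_0$ of an entire family $r_\pm(s)\in\fb_\pm(s)$ in a finite-dimensional space. Put $r(s)=r_+(s)r_-(s)$. Lemma \ref{global open}(2) shows that $\cP_{r(s)}(E(f,s))$ vanishes identically. By \eqref{key}, $\ell_{r(s_0)}(\,\cdot\,,s_0)=0$. Lemma \ref{global closed}(2) now shows that the point
\[Z+D^++D^-+(D^++D^-)^{-1}\]
kills $\fb_+\fb_-$. If it kills $\fb_\mp$, then $Z+D^\pm+(D^\pm)^{-1}$ kills $\fa(\Pi)$, and we are done. This settles the case $A=\C$.

As $A$ is local, in the other case it is enough to show that $\fb_++\fb_-$ is the unit ideal. If it is not, there are descents $\widetilde\psi_\pm$ of the parameter of $\Pi$ such that
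\[\widetilde\psi_+\boxplus D^+\boxplus(D^+)^\vee\quad\text{and}\quad\widetilde\psi_-\boxplus D^-\boxplus(D^-)^\vee\]
agree on $\Sigma$. They also agree at the split places, so they are equal by \cite{JS}. Apply $1-\kappa$ to both, as formal sums, and compare the coefficients of $\kappa D^+=\widetilde\tau^-|\cdot|^{-(b-1)/2}$. The descents contribute nothing, because $\tau[b]$ is not a block of $\Pi$. So the coefficient is $-1$ in the first sum and $0$ in the second, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theorem1}}

We may suppose that $\pi$ is distinguished. At a split place, its two local components are then dual to each other. So $\psi$ and $\psi^\theta$ have the same Satake parameters almost everywhere, and $\psi$ is $\theta$-invariant. Take the chain of Proposition \ref{far}, and write $b_i$ and $x_i$ for the numbers attached to $o_i$.

\emph{Step 1.} Let $Z=Z^{(0)}$ be an $A$-point of $A(\pi)$. Suppose that Proposition \ref{lifting} applies at each step of the chain, which is the case if $A=\C$. Let $Z^{(i)}$ be the point reached after lengthening $o_i$. During that stage we add the divisors
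\[D_{i,j}=\widetilde\tau_{i,j}|\cdot|^{-x_i-j},\qquad 1\le j\le c_i,\]
and their inverses, where each $\widetilde\tau_{i,j}$ is a descent of $o_i$. Fix $v\in\Sigma$. The divisor $D_{i,j}$ is supported in $|e+x_i+j|<\frac12$. With the notation of Proposition \ref{constraint}, it follows that
\begin{equation}\label{bottoms}
B(Z^{(i)})=B(Z^{(i-1)})+\sum_j(D_{i,j}-\kappa D_{i,j}).
\end{equation}
Let $N_i$ be the part of $B(Z^{(i)})$ which lies over the bottoms of the blocks not yet lengthened. Then $N_0=B(Z)$ and $N_k=0$. Restrict \eqref{bottoms} to $e>-x_i-\frac12$. By Proposition \ref{constraint}(1), we get $N_i=N_{i-1}-\kappa D_{i,1}$. Therefore
\begin{equation}\label{B}
B(Z)=\sum_i\widetilde\tau_{o_i}|\cdot|^{-x_i},\qquad \widetilde\tau_{o_i}=\widetilde\tau_{i,1}\otimes\omega.
\end{equation}
The representations on the right do not depend on $v$.

\emph{Step 2.} Let $A=\C$, and put $l=x_i+c_i$. Restrict \eqref{bottoms} to $|e+l|<\frac12$. There $B(Z^{(i)})$ equals $D_{i,c_i}$. By Proposition \ref{constraint}(2), this divisor lists the bottoms of the segments of $Z^{(i)}$ of length $2l+1$. The collection of these segments is stable under inversion. Hence $D_{i,c_i}^{-1}=\kappa^{2l}D_{i,c_i}$, which says that
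\[\widetilde\tau_{i,c_i}^\vee\simeq\widetilde\tau_{i,c_i}\otimes\omega^{b_i-1}\]
at every $v\in\Sigma$. This also holds at the split places, so it holds globally. It then holds for every descent of $o_i$.

Form the isobaric sum $\widetilde\psi$ of Definition \ref{def descent} from the $\widetilde\tau_{o_i}$. By \eqref{B} and the duality just proved, we have $\widetilde\psi-\kappa\widetilde\psi=Z-\kappa Z$ on $\Sigma$. So $Z$ is given by $\widetilde\psi$. In particular $\widetilde\psi$ has trivial central character, and it is a descent of $\psi$. We have shown that, for every square-integrable $\pi$, each $\C$-point of $A(\pi)$ comes from a descent.

\emph{Step 3.} By Step 2, Proposition \ref{lifting} now applies for every $A$. Let $A$ be the localization of $A(\pi)$ at a maximal ideal, and let $Z$ be the tautological point. By \eqref{B}, the divisor $B(Z)$ is defined over $\C$. So is $Z$, by Proposition \ref{constraint}(1). Since $\cR_n\to A$ is surjective, $A=\C$.

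Thus $A(\pi)$ is a finite product of copies of $\C$, indexed by some of the descents of $\psi$. Choose $r_{\widetilde\psi}\in\cR_n$ lifting the corresponding idempotents, and put $\cP_{\widetilde\psi}=\cP_{r_{\widetilde\psi}}$. For the other descents put $\cP_{\widetilde\psi}=0$. Then
\[\cP_r(\varphi)=\sum_{\widetilde\psi}\cP_{\widetilde\psi}(\varphi)\,r(\widetilde\psi)\qquad(r\in\cR_n).\]
By Proposition \ref{satake}, this is the formula of the theorem for $g\in G_n(\A_\Sigma)$. Each $\cP_{\widetilde\psi}$ is $H_n(F_v)$-invariant for $v\notin\Sigma$. At a split place, Schur's lemma then gives the zonal spherical function. \qed

\begin{remark}
Two descents differ at infinitely many inert places, so $r_{\widetilde\psi}$ can be chosen not to involve a given $v\in\Sigma$. Hence, if $\cP_{\widetilde\psi}\neq0$, the function $\Omega_{\widetilde\psi,v}$ comes from an invariant form on $\pi_v$. Each term in Theorem \ref{theorem1} is therefore an $H_n(\A)$-invariant form on $\pi$.
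\end{remark}

\begin{proof}[Proof of Corollary \ref{corollary1}]
For an orbit with two elements, the only choice is $\widetilde\tau_o=\mathrm{AI}(\tau)$, and it satisfies the duality condition. For a fixed block $\tau[b]$ there are two choices $\widetilde\tau$.

Consider the partial $L$-functions of $\widetilde\tau$ for $\Sym^2$, $\wedge^2$ and their twists by $\omega$. None of them vanishes at $1$ \cite{Sha}, and their product is $L^S(s,\tau\times\tau)$. So exactly one has a pole at $1$. It is of type $\Sym^2$ if $b$ is odd, and of type $\wedge^2$ if $b$ is even. Moreover
\[L^S(s,\tau,\As)=L^S(s,\widetilde\tau,\Sym^2)\,L^S(s,\widetilde\tau,\wedge^2\otimes\omega).\]
Hence $\widetilde\tau^\vee\simeq\widetilde\tau\otimes\omega^{b-1}$ if and only if the Asai $L$-function has a pole at $1$. By \cite{Fli1,FZ}, this means that $\tau$ is distinguished.

The central character of the resulting isobaric sum is $1$ or $\omega$. Since $2n+1$ is odd, some fixed block has odd degree. Changing its descent multiplies the central character by $\omega$. So a $\theta$-invariant $\psi$ has a descent exactly when its fixed $\tau_i$ are distinguished, and it then has $2^{k-1}$ of them.
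\end{proof}

\section{Distinction of residual representations}

\begin{proof}[Proof of Theorem \ref{theorem2}]
The first assertion is Lemma \ref{poles} together with Proposition \ref{irreducible}. By Theorem \ref{theorem1}, $\psi^+$ has a descent if $\Pi$ is distinguished. By the criterion just proved, for $b\ge1$ the parameter $\psi^+$ has a descent if and only if $\psi$ has one.

Suppose that $\tau\ne\tau^\theta$. The identity \eqref{pair} holds for all $b\ge0$, and $L^S(2s_0,\tau,\As)$ is finite and non-zero \cite{Sha}. By \eqref{ell} and Lemma \ref{global closed}(1), $\Pi$ is distinguished if and only if $\pi$ is.

Suppose that $\tau=\tau^\theta$. We have $\pi_{\tau,s_0}=0$ by Lemma \ref{first letter}. So Proposition \ref{identity}(2), applied to $\tau\nu^s\rtimes\pi$, gives
\[\cP(\Res_{s_0}E(f,s))=\Res_{s_0}\cP(E(f,s)).\]
If $\Pi$ is distinguished, then so is $\pi$, by Lemma \ref{global open}(1).

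Conversely, let $\pi$ be distinguished and let $\psi^+$ have a descent. We use the Eisenstein series of $\tau\nu^s\rtimes\Pi$. By Lemma \ref{global open}(1), it is enough to show that $\cP(E(f,s))$ is not identically zero. For $b\ge1$ this follows from \eqref{key} and Lemma \ref{global closed}(1).

Let $b=0$, so that $s_0=\frac12$. We claim that $E(f,s)$ has at most a simple pole there. Exponents which begin with $[-\frac12,\frac12]_\tau$ come from $E^{\GL}(f^-,s)$, whose pole is at most simple. By Lemma \ref{poles}(1) and (E1), the polar coefficients of order at least two are therefore square-integrable. Their parameter would contain $\tau[2]$ twice, so they vanish. This proves the claim.

Since $\psi^+$ has a descent, $L^S(s,\tau,\As)$ has a pole at $1$. By Lemma \ref{global closed}(1), some $\ell(f,s)/(s-s_0)$ has a double pole. By Proposition \ref{identity}(1), so does $\cP(E(f,s))$.
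\end{proof}

For parameters without repeated $\tau_i$, and up to central values, this reduces the converse of Corollary \ref{corollary1} to the generic case.

\begin{theorem}\label{converse}
Let $\psi=\boxplus_i\tau_i[b_i]$ be a parameter with the $\tau_i$ distinct. Let $\psi_0$ be the sum of the $\tau_i[1]$ with $b_i$ odd, and suppose that $\psi_0$ is the parameter of a distinguished representation $\pi_0$. Let $S$ be a finite set outside which $\pi_0$ and the $\tau_i$ are unramified and $\pi_0$ matches $\psi_0$. Suppose that $L^S(\frac12,\tau_i\times\tau_j)\ne0$ whenever $b_i-b_j$ is odd. Then $\psi$ is the parameter of a distinguished representation if and only if it has a descent.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{theorem1}. For sufficiency, start from $\pi_0$ and let $s_0$ run through $\frac12,1,\frac32,\dots$. At each value, lengthen once each of the $d$ blocks with $x_i\in s_0+\Z_{\ge0}$, taking conjugate blocks consecutively.

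Before this step, every block $\tau[2x+1]$ of the current parameter has $x\le s_0-\frac12$. So \eqref{GK} involves only values at points $\ge1$ and the central values of the hypothesis. It has a pole of order $d$, which comes from the exterior square when $s_0=\frac12$. By $(*)$ and Lemma \ref{chain} with $c=1$, all the residues are non-zero.

Each $\theta$-invariant parameter in this chain has a descent, since its fixed cuspidal constituents are among those of $\psi$. By Theorem \ref{theorem2}, the last representation is distinguished.
\end{proof}

Corollary \ref{corollary2} is the case $\psi_0=\mathbf 1[1]$, where $\pi_0$ is the trivial representation of the trivial group. In that case the local factors of $L(s,\tau_i)$ are finite at $\frac12$, so the hypothesis does not depend on $S$.

\begin{example}
Let $\tau$ be a $\theta$-invariant cuspidal representation of $\mathrm{PGL}_2(\A_E)$, and let $\psi=\tau[2]\boxplus\mathbf 1[1]$ be the Saito--Kurokawa parameter of $\Sp_4$. The representations $\widetilde\tau^\pm$ have central character $1$ or $\omega$.

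In the first case, $\psi$ is the base change of a parameter over $F$. Yet it has no descent, so no square-integrable representation with this parameter is distinguished.

In the second case, $\psi$ is not such a base change. Yet the residual representation with this parameter is distinguished whenever $L(\frac12,\tau)\ne0$. So, outside the generic spectrum, Galois periods do not detect base change, and the twist in Definition \ref{def descent} cannot be omitted.
\end{example}

\end{document}
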